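# Heat kernels of stable-like processes in arbitrary open sets with arbitrary killing

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove two-sided heat kernel estimates for a possibly non-symmetric stable-like process killed on leaving an arbitrary open set and by an arbitrary non-negative potential. The constants depend on neither the set nor the potential. The estimates involve only truncated mean lifetimes. A second form, in terms of local principal eigenvalues, has the exact exponential rate. We deduce a necessary and sufficient condition for the approximate factorization of the heat kernel, the exact threshold time for intrinsic ultracontractivity, and the existence and value of the quenched limit for stable processes in a Poissonian potential.

## 1. Introduction

### 1.1 Setting

Let $(M,d)$ be a locally compact separable metric space. Let $\mu$ be a non-atomic Radon measure with $0<V(x,r):=\mu(B(x,r))<\infty$, and write $dx$ for $\mu(dx)$. Let $\phi$ be an increasing homeomorphism of $(0,\infty)$.

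Let $Y,\widehat Y$ be Hunt processes on $M$ with jointly continuous transition densities $q(t,x,y)$ and $q(t,y,x)$, and with Lévy systems $J(x,y)\,dy\,dt$ and $J(y,x)\,dy\,dt$. We assume that there are $A_0\ge1$, $\beta>0$, $\alpha_2\ge\alpha_1>0$ and $T_0\in(0,\infty]$ such that

$$\frac{V(x,R)}{V(x,r)}\le A_0\Big(\frac Rr\Big)^{\beta},\qquad A_0^{-1}\Big(\frac Rr\Big)^{\alpha_1}\le\frac{\phi(R)}{\phi(r)}\le A_0\Big(\frac Rr\Big)^{\alpha_2}\qquad(r\le R),\tag{H1}$$

and, with comparison constant $A_0$,

$$q(t,x,y)\asymp\frac1{V(x,\phi^{-1}(t))}\wedge\frac t{V(x,d(x,y))\phi(d(x,y))}\qquad(t<T_0),\tag{H2}$$

$$J(x,y)\asymp\frac1{V(x,d(x,y))\phi(d(x,y))}.\tag{H3}$$

This is the framework of Cho and Song [12], with reverse volume doubling weakened to the absence of atoms. The basic example is the fractional Laplacian on $\mathbb R^d$, with $\phi(r)=r^\alpha$ and $T_0=\infty$.

Let $D\subset M$ be **any** open set. Let $\kappa\ge0$ be **any** measure on $D$ that is the Revuz measure of positive continuous additive functionals $A,\widehat A$ of the killed processes $Y^D,\widehat Y^D$. For example, $\kappa$ may be $0$, or any locally bounded function on $D$, with no restriction on its growth at $\partial D$ or at infinity.

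Let $X$ be $Y$ killed on leaving $D$, or when $A$ exceeds an independent standard exponential variable. Denote its lifetime by $\zeta$ and its semigroup by $P_t$, and put $\zeta=0$ for starting points outside $D$. Hats denote dual objects. The processes $X,\widehat X$ are strong Markov and in duality, and their jumps within $D$ are governed by the kernels above ([22]; see [12, §2]).

The heat kernel $p(t,x,y)$ is the integral of the product of the densities of $P_s(x,\cdot)$ and $\widehat P_{t-s}(y,\cdot)$. By duality this does not depend on $s\in(0,t)$. It is a density for both semigroups, satisfies the Chapman–Kolmogorov equation everywhere, and is at most $q$.

For open $U\subset M$, put $\tau_U=\inf\{s\ge0:Y_s\in M\setminus U\}$ and $\zeta_U=\zeta\wedge\tau_U$. Let $X^U,P^U_t,p^U$ refer to killing at $\zeta_U$, that is, to the pair $(D\cap U,\kappa|_{D\cap U})$. Define

$$\lambda(U)=-\lim_{s\to\infty}s^{-1}\log\|P^U_s1\|_\infty\in[0,\infty].$$

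For bounded $U$ the kernel $p^U(s,\cdot,\cdot)$ is bounded and lives on a set of finite measure. So $\lambda(U)$ is the principal Dirichlet eigenvalue in $D\cap U$, with potential $\kappa$. It equals $\infty$ if $D\cap U=\emptyset$. Our estimates use

$$h_t(x)=\frac{\mathbb E_x[\zeta\wedge t]}t,\qquad \widehat h_t(x)=\frac{\widehat{\mathbb E}_x[\widehat\zeta\wedge t]}t,\qquad\Lambda_t(z)=t\,\lambda\big(B(z,\phi^{-1}(t))\big).$$

These are elliptic quantities. Indeed, $h_t$ is comparable to $w=\mathbb E_\cdot[1-e^{-\zeta/t}]$, which solves the torsion problem $w-t\mathcal Lw=1$ for the generator $\mathcal L$ of $X$.

### 1.2 Previous results

Chen, Kim and Song [9] obtained sharp Dirichlet heat kernel estimates for the fractional Laplacian in $C^{1,1}$ sets. Bogdan, Grzywny and Ryznar [2] proved the *approximate factorization*

$$p(t,x,y)\asymp\mathbb P_x(\zeta>t)\,\widehat{\mathbb P}_y(\widehat\zeta>t)\,q(t,x,y)\tag{F}$$

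in fat sets, that is, sets containing a ball of comparable radius near each point and at each scale. Cho, Kim, Song and Vondraček [10], and then Cho and Song [12], extended (F) to the setting above, for fat $D$ and at most critical $\kappa$.

Outside this class (F) can fail, and two-sided estimates were found for particular families: horn-shaped regions [8], supercritical point singularities [11], and confining potentials comparable to a radial profile [16, 6].

For arbitrary open sets, the known results include the elliptic boundary Harnack principle [3, 5] and ground state estimates for stable processes [17]. Recently the exponential decay rate of the survival probability of Lévy processes was identified [18]. To our knowledge, no two-sided heat kernel estimate was known for arbitrary open sets, even for the fractional Laplacian with $\kappa=0$.

### 1.3 New results

For $f\ge0$ put

$$\mathcal I_t[f](x,y)=h_t(x)\,\widehat h_t(y)\int_Mq(t,x,z)\,f(z)\,q(t,z,y)\,dz .$$

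The weights below are understood to vanish where $h_t=0$ or $\Lambda_t=\infty$, respectively.

**Theorem 1.** *There are $c,C,N>0$, depending only on $A_0,\beta,\alpha_1,\alpha_2$, such that the following hold on $D\times D$ for every $D$, every $\kappa$ and every $t<T_0$.*

*(a)* $\quad c\,\mathcal I_t\big[e^{-C/h_t}\big]\le p(t,\cdot,\cdot)\le C\,\mathcal I_t\big[e^{-c/h_t}\big].$

*(b) For each $\theta\in(0,1)$, with $C_\theta$ depending also on $\theta$,*
$$c\,\mathcal I_t\big[(1+\Lambda_t)^{-N}e^{-\Lambda_t}\big]\le p(t,\cdot,\cdot)\le C_\theta\,\mathcal I_t\big[e^{-\theta\Lambda_t}\big].$$

*(c) If $Y$ is symmetric and $\alpha_2<2$, then* $\;p(t,\cdot,\cdot)\le C\,\mathcal I_t\big[(1+\Lambda_t)^{N}e^{-\Lambda_t}\big].$

The formula says that a surviving path jumps from $x$ to a single favourable place $z$, waits there, and jumps to $y$. Integrals of this shape appeared for radial confining potentials in [16, 6]. The reciprocal of the torsion function acts as an effective potential, as in the landscape theory of [1].

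Some polynomial gap between (b) and (c) is unavoidable. Take the fractional Laplacian and suppose that $p(1,\cdot,\cdot)\asymp\mathcal I_1[\Theta(\Lambda_1)]$ uniformly in $D$ and $\kappa$. Constant potentials force $\Theta(\Lambda)\asymp\Lambda^2e^{-\Lambda}$ for large $\Lambda$. For a small ball $D=B(0,r)$ this would give $p(1,0,0)\le Ce^{-\lambda(D)}$. In fact $p(1,0,0)\asymp r^{-d}e^{-\lambda(D)}$.

The first consequence of Theorem 1 determines exactly when (F) holds.

**Theorem 2.** *For $T_1\in(0,T_0]$ the following are equivalent.*

1. *(F) holds on $(0,T_1)\times D\times D$.*
2. *The upper bound in (F) holds there.*
3. *$\sup\{\Lambda_t(x):x\in D,\ t<T_1\}<\infty$.*

*In this case $\mathbb P_x(\zeta>t)\asymp h_t(x)$ and $\widehat{\mathbb P}_x(\widehat\zeta>t)\asymp\widehat h_t(x)$.*

Call $P_t$ *intrinsically ultracontractive* (IU) if $p(t,x,y)\asymp a(x)b(y)$ on $D\times D$ for some positive functions $a,b$. In the setting of the next theorem, $P_t$ is then Hilbert–Schmidt and $a,b$ are comparable to the ground states, so this is the usual notion. Earlier criteria were stated through survival probabilities [17], required regular potentials [14], or gave separate necessary and sufficient conditions [7].

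**Theorem 3.** *Let $M=\mathbb R^d$ with Lebesgue measure, $\phi(r)=r^\alpha$, $T_0=\infty$ and $D\neq\emptyset$. Put*
$$L=\liminf_{|z|\to\infty}\frac{\lambda(B(z,1))}{\log|z|}.$$
*Then $P_t$ is IU if $tL>2(d+\alpha)$, and is not IU if $tL<2(d+\alpha)$. In particular, $P_t$ is IU for all $t>0$ if and only if $L=\infty$.*

Finally, let $Y$ be the isotropic $\alpha$-stable process and $D=\mathbb R^d$. Let $\kappa(x)=\sum_iW(x-\xi_i)$, where $\{\xi_i\}$ is a Poisson process of intensity $\rho$. Here $W\ge0$ is bounded, compactly supported and not a.e. zero. Let $\omega_d$ be the volume of the unit ball and $\lambda_1$ its principal eigenvalue for $Y$. Put
$$c_\rho=\min_{r>0}\{\rho\omega_dr^d+\lambda_1r^{-\alpha}\}.$$
With $\mathbf E$ the average over $\{\xi_i\}$, the theorem of Donsker–Varadhan and Ôkura [13, 19] states that

$$\log\mathbf E\,\mathbb P_0(\zeta>t)=-(c_\rho+o(1))\,t^{d/(d+\alpha)}\qquad(t\to\infty).\tag{1.1}$$

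For the almost sure behaviour, Kaleta and Pietruska-Pałuba [15] found the order $t^{d/(d+\alpha)}$, with different upper and lower constants; see also [21]. We obtain the limit.

**Theorem 4.** *Almost surely, for all $x,y\in\mathbb R^d$,*
$$\lim_{t\to\infty}\frac{\log\mathbb P_x(\zeta>t)}{t^{d/(d+\alpha)}}=-\Big(\frac{d+\alpha}d\Big)^{\frac\alpha{d+\alpha}}c_\rho,\qquad\lim_{t\to\infty}\frac{\log p(t,x,y)}{t^{d/(d+\alpha)}}=-\Big(\frac{2(d+\alpha)}d\Big)^{\frac\alpha{d+\alpha}}c_\rho .$$

Sections 2–6 prove Theorem 1. Sections 7 and 8 prove Theorems 2–4, and Section 9 gives two explicit examples.

## 2. Normalization and free estimates

Fix $t<T_0$. Replace $d$ by $d/\phi^{-1}(t)$, $\phi(r)$ by $\phi(r\phi^{-1}(t))/t$, and $Y_s$ by $Y_{ts}$. This preserves (H1)–(H3) with the same constants. In Sections 2–6 we therefore assume $t=1=\phi(1)<T_0$ and write $h,\widehat h,\Lambda$ without the index.

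In these sections constants depend only on $A_0,\beta,\alpha_1,\alpha_2$, and on $\theta$ where it appears. Every statement about $X$ therefore also applies to $\widehat X$ and to each $X^U$.

Put
$$k(x,y)=\frac1{V(x,1+d(x,y))\,\phi(1+d(x,y))}.$$
We compose kernels as operators and treat functions as multiplication operators. Inequalities between operators are pointwise inequalities between kernels. Thus $\mathcal I_1[f]\asymp h\,kfk\,\widehat h$.

Let $\nu=\beta/\alpha_1$ and $\delta=1\wedge(\alpha_1/2)$. For $0<s\le1$ and $r>0$ we have

$$k(x,y)\asymp k(y,x)\asymp q(1,x,y),\qquad k(x,y')\le C(1+d(y,y'))^{\beta+\alpha_2}k(x,y),\tag{2.1}$$

$$\int k(x,y)(1+d(x,y))^\delta dy\le C,\qquad kk\le Ck,\qquad k(x,z)V(z,1)k(z,y)\le Ck(x,y),\tag{2.2}$$

$$J\ge ck,\qquad q(s,\cdot,\cdot)\le Cs^{-\nu}k,\qquad J+s^{-1}q(s,\cdot,\cdot)\le Ck\ \text{ on }\{d\ge1\},\tag{2.3}$$

$$\int_{B(x,r)^c}\big(J(x,y)+s^{-1}q(s,x,y)\big)dy\le\frac C{\phi(r)},\qquad\mathbb P_x\big(Y_s\in B(x,\tfrac14\phi^{-1}(s))\big)\ge c.\tag{2.4}$$

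These follow directly from (H1)–(H3), with the integrals summed over dyadic annuli. For the last two bounds in (2.2), note that one of $d(x,z)$, $d(z,y)$ is at least $d(x,y)/2$. By (2.1), moving either argument of $k$ a bounded distance changes $k$ by a bounded factor. We use this without comment.

Next,
$$\mathbb P_x(\tau_{B(x,r)}\le s)\le Cs/\phi(r)\qquad(s\le1).\tag{2.5}$$
To see this, we may assume $s\le\phi(r)$. The strong Markov property and (2.4) then give
$$c\,\mathbb P_x(\tau_{B(x,r)}\le s)\le\mathbb P_x\big(Y_s\in M\setminus B(x,r/2)\big)\le Cs/\phi(r).$$
Splitting the integral at distance $1$ from $x$, we also get
$$(P_sk)(x,y)\le C\,(P_s1(x)+s)\,k(x,y)\le Ck(x,y)\qquad(s\le1).\tag{2.6}$$

For open $U\subset B(z,1)$ let $H_U(s)=\int P^U_s1(w)\,dw$. Submultiplicativity and (2.3) give, for $s>0$ and $0<\varepsilon\le1$,
$$e^{-(s+\varepsilon)\lambda(U)}\le\|P^U_{s+\varepsilon}1\|_\infty\le C\varepsilon^{-\nu}H_U(s)/V(z,1).\tag{2.7}$$
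Also $H_U(s)\le\mu(U)\|P^U_s1\|_\infty$. Hence $\lambda(U)=-\lim s^{-1}\log H_U(s)$. This shows that $\Lambda$ is measurable. Since $H_U=\widehat H_U$, it also shows that $\widehat\Lambda=\Lambda$. Taking $s=1$ and $\varepsilon=1/(1+\Lambda(z))$ in (2.7) yields
$$H_{B(z,1)}(1)\ge c\,V(z,1)\,(1+\Lambda(z))^{-\nu}e^{-\Lambda(z)}.\tag{2.8}$$

## 3. The boundary factor and the lower bound

Under $\mathbb P_x$, write $\sigma=\tau_{B(x,1)}$. The first lemma is a version of an estimate of [3], [5] and [12, §3]. We give a short proof that is uniform in the killing.

**Lemma 3.1.** *We have $\mathbb P_x(\sigma<\zeta)\le C\,\mathbb E_x[\sigma\wedge\zeta\wedge1]$. Consequently $h(x)\asymp\mathbb E_x[\sigma\wedge\zeta\wedge1]$.*

*Proof.* Let $\zeta'$ be the minimum of $\zeta$ and a further independent standard exponential variable. Fix $x_0$. Put $B_n=B(x_0,2^{-n})$, $\eta=2^{-\alpha_2-1}$ and
$$v(x)=\mathbb P_x(\tau_{B_0}<\zeta')-K\,\mathbb E_x[\tau_{B_0}\wedge\zeta'].$$
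We claim that, for a suitable constant $K$, we have $v\le\eta^n$ on $B_n$ for all $n$. Clearly $v\le1$ everywhere. If the claim holds up to $n$, then
$$v\le\eta^n+\sum_{j=1}^n\eta^{j-1}1_{M\setminus B_j}.$$

Let $x\in B_{n+1}$, $S=\tau_{B(x,2^{-n-2})}$ and $a=\mathbb E_x[S\wedge\zeta']$. For $j\le n$, landing outside $B_j$ at time $S$ requires a jump of length at least $2^{-j-2}$. By the Lévy system and (2.4),
$$\mathbb P_x(Y_S\notin B_j,\ S<\zeta')\le C2^{j\alpha_2}a.$$
Since $\sum_j\eta^{j-1}2^{j\alpha_2}<\infty$, the strong Markov property gives
$$v(x)=\mathbb E_x[v(Y_S);S<\zeta']-Ka\le\eta^n\,\mathbb P_x(S<\zeta')+(C_1-K)a.$$
By (2.5) and Markov's inequality, $\mathbb P_x(S<\zeta')\le C_22^{n\alpha_2}s+a/s$ for $s\le1$, with $C_2\ge1$. Take $s=\eta^{n+1}/C_2$. Then
$$v(x)\le\eta^{n+1}+(C_2/\eta+C_1-K)a.$$
So $K=C_1+C_2/\eta$ proves the claim, and hence $v(x_0)\le0$.

It follows that
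$$e^{-1}\mathbb P_{x_0}(\sigma\le1,\ \sigma<\zeta)\le\mathbb P_{x_0}(\sigma<\zeta')\le K\,\mathbb E_{x_0}[1-e^{-\sigma\wedge\zeta}]\le K\,\mathbb E_{x_0}[\sigma\wedge\zeta\wedge1].$$
Also $\mathbb P_{x_0}(1<\sigma<\zeta)\le\mathbb E_{x_0}[\sigma\wedge\zeta\wedge1]$. This proves the first assertion. The second follows from $\zeta\wedge1\le\sigma\wedge\zeta\wedge1+1_{\{\sigma<\zeta\}}$. ∎

**Lemma 3.2.** *With $N_1=2\nu+2$,*
$$\mathbb E_x[k(Y_\sigma,y);\ \sigma\le1,\ \sigma<\zeta]\le Ch(x)k(x,y),\tag{3.1}$$
$$P_s\le Cs^{-N_1}\,hk\widehat h\qquad(0<s\le1).\tag{3.2}$$

*Proof.* In (3.1), Lemma 3.1 handles the event $d(x,Y_\sigma)<2$. By the Lévy system and (2.3), the remaining part is at most $C\,\mathbb E_x[\sigma\wedge\zeta\wedge1]\,(kk)(x,y)$.

For (3.2), split according to whether $\sigma>s$. By (2.6), (3.1) and $\mathbb P_x(\zeta>s)\le h(x)/s$, we get $P_sk\le Cs^{-1}hk$. By (2.3), $P_{2s}\le Cs^{-\nu-1}hk$. Dually, $P_{2s}\le Cs^{-\nu-1}k\widehat h$. Compose the two bounds. ∎

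Lower bounds in fat sets use a jump into an interior ball. No such ball is available here. Instead we use jumps of all lengths, thinned to the rate $k$, in the spirit of Meyer's decomposition.

**Lemma 3.3.** *There are functions $a_s\ge0$ with $\int_0^{1/2}a_s(x)\,ds\ge ch(x)$ such that, for all $u>0$,*
$$p(u,x,y)\ge c\int_0^{u\wedge1/2}a_s(x)\,(kP_{u-s})(x,y)\,ds.$$

*Proof.* Put $\pi=c_0k/J$ off the diagonal and $\pi=0$ on it. Choose $c_0$ so that $\pi\le1$ and $c_0\int k(z,w)\,dw\le1$. For $s<\zeta$ let
$$L_s=\prod_{r\le s}\big(1-\pi(X_{r-},X_r)\big).$$
By the Lévy system, $\sum_{r\le s}\pi(X_{r-},X_r)$ has finite expectation. Therefore, on $\{u<\zeta\}$,
$$1\ge1-L_u=\sum_{s\le u}L_{s-}\,\pi(X_{s-},X_s).$$
Multiply by $g(X_u)$, where $g\ge0$. The strong Markov property at the jump times, followed by the Lévy system formula, gives
$$P_ug(x)\ge c_0\,\mathbb E_x\int_0^{u\wedge\zeta}L_s\,(kP_{u-s}g)(X_s)\,ds\ge c\int_0^ua_s(x)\,(kP_{u-s}g)(x)\,ds,$$
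where $a_s(x)=\mathbb E_x[L_s;\ s<\sigma\wedge\zeta]$. Apply this at time $u-\varepsilon$ with $g=p(\varepsilon,\cdot,y)$, and let $\varepsilon\downarrow0$. This gives the pointwise inequality.

Now put $S=\sigma\wedge\zeta\wedge\frac12$. Then
$$\mathbb E_x\int_0^S(1-L_s)\,ds\le\tfrac12\,\mathbb E_x\sum_{s<S}\pi(X_{s-},X_s)\le\tfrac12\,\mathbb E_xS.$$
Hence $\int_0^{1/2}a_s(x)\,ds\ge\frac12\mathbb E_xS\ge ch(x)$, by Lemma 3.1. ∎

**Proof of the lower bound in Theorem 1(b).** Lemma 3.3 and its dual give
$$p(1,x,y)\ge c\int_0^{1/2}\!\!\int_0^{1/2}a_s(x)\,\widehat a_{s'}(y)\,(kP_{1-s-s'}k)(x,y)\,ds\,ds'.$$
Since $\int_{B(w,1)}V(z,1)^{-1}dz\le C$, we have $P_u\ge c\int P_u^{B(z,1)}\,V(z,1)^{-1}dz$. So for $0<u\le1$,
$$(kP_uk)(x,y)\ge c\int k(x,z)\,\frac{H_{B(z,1)}(u)}{V(z,1)}\,k(z,y)\,dz.$$
Now use $H_{B(z,1)}(u)\ge H_{B(z,1)}(1)$ and (2.8), and integrate in $s$ and $s'$. ∎

## 4. A uniform spectral bound

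Without symmetry, a spectral radius does not in general control norms at finite times. We show that here it does, uniformly in the killing.

**Proposition 4.1.** *Let $\theta\in(0,1)$, let $U$ be open, and let $n$ be a real number with $1\le n\le\lambda(U)$. Then $\|P^U_s1\|_\infty\le C_\theta e^{-\theta ns}$ for all $s\ge0$.*

*Proof.* Replace $D$ by $D\cap U$ and renormalize at time $1/n$. We may then assume $U=M$ and $n=1$.

*Step 1: a local bound.* Let $R=\int_0^{3/2}P_u\,du$. By the dual of Lemma 3.1,
$$\int_0^1(kP_u)(x,y)\,du\ge c\,k(x,y)\,\widehat{\mathbb E}_y[\widehat\sigma\wedge\widehat\zeta\wedge1]\ge c\,k(x,y)\widehat h(y).$$
Lemma 3.3 therefore gives $R\ge c\,hk\widehat h$.

Fix $o\in D$. Put $f=k(o,\cdot)\widehat h$ and $g=V(o,1)\,h\,k(\cdot,o)$. The function $g$ is bounded and $g(o)>0$. By (2.2), $R(x,y)\ge c\,g(x)f(y)$. With $I(s)=\langle f,P_sg\rangle$, we obtain for every $j\geq1$
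$$(cI(s))^jg\le(RP_s)^jg\le(3/2)^j\,\|P_{js}1\|_\infty\,\|g\|_\infty.$$
Taking $j$-th roots and using $\lambda(M)\ge1$ gives $I(s)\le Ce^{-s}$.

By (3.2) and (2.1), $p(1,o,\cdot)\le Cf$ and $P_11_{B(o,r)}\le Cr^{N_2}g$ for $r\ge1$, where $N_2=2\beta+\alpha_2$. Writing $P_s=P_1P_{s-2}P_1$ for $s>2$, we conclude that
$$P_s1_{B(o,r)}(o)\le Cr^{N_2}e^{-s}\qquad(r\ge1).\tag{4.1}$$
For $s\le2$ this is trivial.

*Step 2: from local to global.* We use a quantitative form of Brandenburg's trick [4]. Put
$$a(s)=e^s\|P_s1\|_\infty,\qquad b(s)=1\vee\Big(e^s\sup_x\int p(s,x,y)(1+d(x,y))^\delta dy\Big).$$
By (2.2), $b(1)\le C$. Since $(1+d(x,y))^\delta\le(1+d(x,z))^\delta+(1+d(z,y))^\delta$, we have $b(2s)\le1\vee2a(s)b(s)$.

By (4.1), $a(s)\le Cr^{N_2}+r^{-\delta}b(s)$ for all $r\ge1$. Choosing $r=b(s)^{1/(N_2+\delta)}$ gives $a(s)\le Cb(s)^\gamma$, where $\gamma=N_2/(N_2+\delta)<1$. Thus $b(2s)\le Cb(s)^{1+\gamma}$, and so
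$$\log a(2^j)\le\log b(2^j)\le C(1+\gamma)^j.$$
Since $1+\gamma<2$, we can fix $j$, independently of $D$ and $\kappa$, so that the right side is at most $(1-\theta)2^j$. Then $\|P_{2^j}1\|_\infty\le e^{-\theta2^j}$. Submultiplicativity finishes the proof. ∎

## 5. Decay when all local eigenvalues are large

**Proposition 5.1.** *Let $n\ge0$ be an integer, and suppose that $\lambda(B(z,\frac14))\ge n$ for all $z\in M$.*

*(a) For $\theta\in(0,1)$ and $s\le1$, we have $P_sk\le C_\theta e^{-\theta ns}k$.*

*(b) Suppose that $Y$ is symmetric and $\alpha_2<2$. Put $\varepsilon=1/(n+4)$. Then $kP_{j\varepsilon}k\le Ce^{-nj\varepsilon}k$ for all integers $0\le j\le n+4$.*

*Proof of (a).* Fix $\theta'\in(\theta,1)$. Let $u=K/n$, where $1\le K\le n$. Proposition 4.1 and (2.5) give
$$P_u1(x)\le P_u^{B(x,1/4)}1(x)+Cu\le C_{\theta'}e^{-\theta'K}+CK/n.$$
Choose first $K$ and then $n_0$ large, depending on $\theta$. By (2.6), $P_uk\le e^{-\theta K}k$ whenever $n\ge n_0$. Iterate this, and use (2.6) for the remaining time. For $n<n_0$, (2.6) alone suffices.

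*Proof of (b).* Let $T=P_\varepsilon$. Since $\alpha_2<2$, (H2) gives
$$\int\big(1\wedge d(x,y)^2\big)\,T(x,y)\,dy\le C\varepsilon.\tag{5.1}$$

*Step 1: IMS localization.* Let $\psi_z(x)=(\frac18-d(x,z))_+$ and $\chi_z(x)=\psi_z(x)\big/\big(\int\psi_w(x)^2dw\big)^{1/2}$. We have $\int\psi_z(x)^2dz\asymp V(x,1)$. For $d(x,y)\le1$ we have $\int(\psi_z(x)-\psi_z(y))^2dz\le d(x,y)^2V(x,2)$. Hence
$$1-\int\chi_z(x)\chi_z(y)\,dz=\tfrac12\int(\chi_z(x)-\chi_z(y))^2dz\le C\big(1\wedge d(x,y)^2\big).$$
By (5.1) and symmetry, for $0\le u\in L^2$,
$$\langle u,Tu\rangle\le\int\langle\chi_zu,T\chi_zu\rangle\,dz+C\varepsilon\|u\|_2^2.$$

Let $B=B(z,\frac14)$. The kernel $T-P^B_\varepsilon$ is symmetric and non-negative. By (2.5), $(T-P^B_\varepsilon)1\le C\varepsilon$ on $B(z,\frac18)$. Moreover, by self-adjointness,
$$\|P^B_\varepsilon\|_{2\to2}=\|P^B_{j\varepsilon}\|_{2\to2}^{1/j}\le\|P^B_{j\varepsilon}1\|_\infty^{1/j}\longrightarrow e^{-\varepsilon\lambda(B)}\le e^{-n\varepsilon}.$$
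So $\langle\chi_zu,T\chi_zu\rangle\le(e^{-n\varepsilon}+C\varepsilon)\|\chi_zu\|_2^2$. Integrating in $z$,
$$\langle u,Tu\rangle\le(e^{-n\varepsilon}+C\varepsilon)\|u\|_2^2.\tag{5.2}$$

*Step 2: short steps.* We use Davies' exponential weights. Let $T_*=T1_{\{d<1\}}$. Fix $w'$, and put $\omega=e^{d(w',\cdot)}$ and $S=\omega T_*\omega^{-1}$. For complex $u\in L^2$, symmetrization, (5.1) and (5.2) give
$$|\langle Su,u\rangle|\le\iint T_*(x,y)\cosh(d(x,y))\,|u(x)||u(y)|\,dx\,dy\le\varrho\|u\|_2^2,$$
where $\varrho=e^{-n\varepsilon}+C\varepsilon$.

The numerical radius $\mathrm w(S)=\sup_{\|u\|_2=1}|\langle Su,u\rangle|$ satisfies $\|S\|\le2\mathrm w(S)$, and also Berger's inequality $\mathrm w(S^j)\le \mathrm w(S)^j$ [20]. So $\|S^j\|\le2\varrho^j$. Consequently
$$\frac{\langle1_{B(w,1)},T_*^j1_{B(w',1)}\rangle}{V(w,1)V(w',1)}\le\frac{C\varrho^je^{-d(w,w')}}{\sqrt{V(w,1)V(w',1)}}\le C\varrho^jk(w,w').$$
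We also have $k(x,z)\le C\int k(x,w)1_{B(w,1)}(z)V(w,1)^{-1}dw$. Using this on both sides of $T_*^j$, and then (2.2), we get $kT_*^jk\le C_1\varrho^jk$ for all $j\ge0$.

*Step 3: long steps.* By (2.3), $T\le T_*+C_2\varepsilon k$. Expand $k(T_*+C_2\varepsilon k)^jk$. There are $\binom ji$ terms containing $i$ factors $C_2\varepsilon k$. By Step 2, each is at most $C_1^{i+1}(C_2\varepsilon)^i\varrho^{j-i}k$. Thus
$$kT^jk\le C_1(\varrho+C_1C_2\varepsilon)^jk\le Ce^{-nj\varepsilon}k,$$
because $n\varepsilon\le1$ and $j\varepsilon\le1$. ∎

## 6. Completion of the proof of Theorem 1

We decompose paths according to the smallest local eigenvalue they encounter. The next lemma bounds the cost of such an encounter.

**Lemma 6.1.** *Let $F$ be closed, $F^*=\{z:d(z,F)<\frac14\}$ and $\Gamma=k1_{F^*}k$. For $0<\varepsilon\le1$, every $x$ and a.e. $y$,*
$$p(\varepsilon,x,y)-p^{M\setminus F}(\varepsilon,x,y)\le C\varepsilon^{-N_1}h(x)\,\Gamma(x,y).$$
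*For every $y$ and a.e. $x$, the same holds with $\widehat h(y)$ in place of $h(x)$.*

*Proof.* If $d(x,F)\le1$ or $d(y,F)\le1$, then $\Gamma(x,y)\ge ck(x,y)$, and (3.2) applies.

Otherwise let $S$ be the entrance time of $Y$ into $F$, so that $S\ge\sigma$. By the strong Markov property and (2.3), for a.e. such $y$ the left side is at most
$$C\,\mathbb E_x[k(Y_S,y);\ S\le1,\ S<\zeta].\tag{6.1}$$
By (2.4), the free process started in $F$ is within distance $\frac14$ of its starting point, at any given time in $[0,1]$, with probability at least $c$. Hence, for every $w$,
$$\mathbb E_w[k(Y_S,y);\ S\le1]\le C\,\mathbb E_w[1_{F^*}(Y_1)k(Y_1,y)]\le C\,\Gamma(w,y).$$
So (6.1) is at most $C\,\mathbb E_x[\Gamma(Y_\sigma,y);\ \sigma\le1,\ \sigma<\zeta]$. Integrating (3.1) bounds this by $Ch(x)\Gamma(x,y)$. The last assertion is the dual statement. ∎

**Proof of the upper bounds in (b) and (c).** Let $\theta\in[\frac12,1)$ in case (b), and $\theta=1$ in case (c). For integers $n\ge0$ put
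$$F_n=\overline{\bigcup\big\{B(z,\tfrac14):\lambda(B(z,\tfrac14))<n\big\}},\qquad U_n=M\setminus F_n.$$
Then $U_0=M$ and the sets $U_n$ decrease. We make two observations.

- Each ball $B(z,\frac14)$ either has $\lambda\ge n$ or is disjoint from $U_n$. So $X^{U_n}$ satisfies the hypothesis of Proposition 5.1.
- If $w\in F_n^*$, then $B(w,1)$ contains a ball with $\lambda<n$. So $F_n^*\subset\{\Lambda<n\}$.

By Proposition 5.1(a), $P_1^{U_n}\le CP^{U_n}_{1/2}k\le Ce^{-n/4}k\to0$. Therefore
$$P_1=\sum_{n\ge0}\big(P_1^{U_n}-P_1^{U_{n+1}}\big).$$

Fix $n$. Put $m=n+4$, $\varepsilon=1/m$, $T=P_\varepsilon^{U_n}$ and $T'=P_\varepsilon^{U_{n+1}}\le T$. Telescoping gives
$$P_1^{U_n}-P_1^{U_{n+1}}\le\sum_{i+j=m-1}T^i(T-T')T^j.\tag{6.2}$$
For $1\le i\le m$ we have
$$T^i\le Cm^{2N_1}e^{-\theta ni\varepsilon}\,hk\widehat h.$$
For $i=1$ this follows from (3.2), since $n\varepsilon\le1$. For $i\ge2$, apply (3.2) to the outer factors of $T\,T^{i-2}\,T$, and Proposition 5.1 to $kT^{i-2}k$.

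Bound $T-T'$ by Lemma 6.1, applied to $X^{U_n}$ and $F_{n+1}$. Use the form with $\widehat h$ when $j=0$, and the form with $h$ otherwise. Since $h,\widehat h\le1$ and $kk\le Ck$, each of the $m$ terms in (6.2) is at most
$$Cm^{5N_1}e^{-\theta n}\;h\,k\,1_{\{\Lambda<n+1\}}\,k\,\widehat h.$$
Summing over $n$ gives
$$P_1\le C\,h\,k\,(1+\Lambda)^{5N_1+1}e^{-\theta\Lambda}\,k\,\widehat h.$$
This proves (c). It also proves (b), since the power is absorbed by slightly decreasing $\theta$. ∎

**Proof of (a).** Let $z\in D$. If $\Lambda(z)\ge1$, then Lemma 3.1 and Proposition 4.1 give $h(z)\le C\,\mathbb E_z[\zeta_{B(z,1)}]\le C/\Lambda(z)$. Since $0<h\le1$ on $D$, in all cases
$$\Lambda(z)\le C/h(z),\qquad\text{and dually}\qquad\Lambda(z)\le C/\widehat h(z).\tag{6.3}$$
The lower bound in (a) now follows from that in (b).

For the upper bound, let $z\in M$ with $\Lambda(z)<\infty$. Put $B=B(z,1)$ and $\varepsilon=1/(1+\Lambda(z))$. By (2.7) there is $x\in B$ with $P^B_{2\varepsilon}1(x)\ge e^{-2}$. Let $E=\{P^B_\varepsilon1\ge e^{-2}/2\}\subset B$. Then $P^B_\varepsilon1_E(x)\ge e^{-2}/2$, so $\mu(E)\ge c\varepsilon^\nu V(z,1)$ by (2.3).

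On $E$ we have $h\ge\varepsilon e^{-2}/2$. With $c_1=e^{-2}/8$ we obtain
$$\frac1{V(z,1)}\int_{B(z,1)}e^{-c_1/h(w)}dw\ge c\,(1+\Lambda(z))^{-\nu}e^{-\Lambda(z)/4}\ge c\,e^{-\Lambda(z)/2}.$$
By Fubini's theorem, $ke^{-\Lambda/2}k\le C\,ke^{-c_1/h}k$. Now apply (b) with $\theta=\frac12$. ∎

## 7. Factorization and intrinsic ultracontractivity

**Proof of Theorem 2.** We normalize at a time $t<T_1$. Constants may now depend on the constant in the assumed condition, but not on $t$. Clearly 1 implies 2.

*2 implies 3.* Let $x\in D$. Theorem 1(a) shows that $\mathbb P_x(\zeta>1)>0$. Integrate the upper bound in (F) over $y$ and divide by this probability. We get
$$\int k(x,y)\,\widehat{\mathbb P}_y(\widehat\zeta>1)\,dy\ge c.$$
By (2.2) there are a constant $K$ and a point $y\in B(x,K)$ with $\widehat h(y)\ge\widehat{\mathbb P}_y(\widehat\zeta>1)\ge c$. By (6.3), $\Lambda(y)\le C$. In the original units this says
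$$\lambda\big(B(x,(K+1)\phi^{-1}(t))\big)\le C/t\qquad(x\in D,\ t<T_1).$$
Condition 3 follows by the scaling of $\phi$.

*3 implies 1.* For $x\in D$ and $z\in B(x,\frac12)$ we have $\Lambda(z)\le\lambda(B(x,\frac12))\le C$. Theorem 1(b) and (3.2) therefore give $P_1\asymp hk\widehat h$. Integrating, and using (2.8),
$$h(x)\ge\mathbb P_x(\zeta>1)\ge\frac{c\,h(x)}{V(x,1)}\int_{B(x,1)}\widehat h\ge c\,h(x)\,\frac{H_{B(x,1)}(1)}{V(x,1)}\ge c\,h(x).$$
The dual estimate is proved in the same way, and (F) follows. ∎

**Proof of Theorem 3.** We first show that $L$ does not depend on the radius of the balls used to define it. Let $r<R$. Normalize so that $r$ becomes $\frac14$, and apply Proposition 5.1(a) to $X^{B(z,R)}$. Iterating the bound at $s=1$ gives, in the original units,
$$\lambda(B(z,R))\ge\theta\inf_{|w-z|<R+r}\lambda(B(w,r))-C_\theta r^{-\alpha}.$$
Since $\theta<1$ is arbitrary and $\lambda$ is monotone in the set, the claim follows. By rescaling we may now take $t=1$.

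Write $\ell=d+\alpha$ and $\langle x\rangle=1+|x|$. Suppose $L>2\ell$. Then $e^{-\theta\Lambda(z)}\le C\langle z\rangle^{-2\ell}$ for some $\theta<1$. We have
$$\langle x-z\rangle^{-\ell}\langle z\rangle^{-\ell}\le C\langle x\rangle^{-\ell}\big(\langle x-z\rangle^{-\ell}+\langle z\rangle^{-\ell}\big).$$
Using this for both $x$ and $y$ in Theorem 1(b), we get
$$p(1,x,y)\le C\,h(x)\langle x\rangle^{-\ell}\;\widehat h(y)\langle y\rangle^{-\ell}.$$
The reverse inequality follows from the lower bound in Theorem 1(b), because $\langle x-z\rangle\le\langle x\rangle\langle z\rangle$ and $\Lambda<\infty$ on $D$. So $P_1$ is IU.

Conversely, suppose $p(1,x,y)\asymp a(x)b(y)$. Fixing one variable and using $p\le q$ gives $a,b\le C\langle\cdot\rangle^{-\ell}$. Thus $H_{B(z,1)}(1)\le C\langle z\rangle^{-2\ell}$. By (2.7), $(1+\varepsilon)L\ge2\ell$ for every $\varepsilon\in(0,1]$. Hence $L\ge2\ell$. ∎

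## 8. Proof of Theorem 4

Let $\ell=d+\alpha$, $u_1(t)=\mathbb P_x(\zeta>t)$ and $u_2(t)=p(t,x,y)$. Since $c_\rho$ is proportional to $\rho^{\alpha/\ell}$, we must show that
$$t^{-d/\ell}\log u_j(t)\longrightarrow-c_{j\ell\rho/d}=-(j\ell/d)^{\alpha/\ell}c_\rho\qquad(j=1,2).$$
We use that, for $t\ge1$,
$$c\,t^{-d/\alpha}\langle x-z\rangle^{-\ell}\le q(t,x,z)\le Ct\,\langle x-z\rangle^{-\ell}.$$

*Upper bound.* Let $R_n=(n+1)^{1/\alpha}+\sqrt d$. Apply Theorem 1(b), integrated over $y$ when $j=1$. For $t\in[n,n+1]$ it gives
$$u_j(t)\le C_{\theta,x,y}\,n^2Z_n,\qquad Z_n=\sum_{i\in\mathbb Z^d}\langle i\rangle^{-j\ell}\,e^{-\theta n\lambda(B(i,R_n))}.$$
For bounded open $U$ and $s>1$, we have $e^{-s\lambda(U)}\le\|P^U_s1\|_\infty\le C\int_U\mathbb P_w(\zeta>s-1)\,dw$. By stationarity and (1.1),
$$\mathbf E\,e^{-s\lambda(U)}\le C|U|\exp\big(-(c_\rho+o(1))s^{d/\ell}\big),$$
where the $o(1)$ does not depend on $U$.

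Take $\gamma\in(d/(j\ell),1)$, so that $\sum_i\langle i\rangle^{-\gamma j\ell}<\infty$. Subadditivity of $r\mapsto r^\gamma$ gives
$$\mathbf E\,Z_n^\gamma\le\exp\big(-(c_\rho+o(1))(\gamma\theta n)^{d/\ell}\big).$$
By Markov's inequality and the Borel–Cantelli lemma, almost surely
$$\limsup_{n\to\infty}n^{-d/\ell}\log Z_n\le-c_\rho\,\theta^{d/\ell}\gamma^{-\alpha/\ell}.$$
Now let $\theta\uparrow1$ and $\gamma\downarrow d/(j\ell)$ along sequences.

*Lower bound.* Let $W$ be supported in $B(0,a)$. Fix $b,\varepsilon>0$, and put
$$r_n=bn^{1/\ell},\qquad R_n'=\exp\big((1+\varepsilon)\rho\omega_dr_n^d/d\big).$$
For large $n$, the ball $B(0,R_n')$ contains at least $c(R_n'/r_n)^d$ disjoint balls of radius $r_n+a$. Independently, each contains no Poisson point with probability $e^{-\rho\omega_d(r_n+a)^d}$. So the probability that none is empty is at most $\exp(-e^{\varepsilon\rho\omega_dr_n^d/2})$ for large $n$. This is summable. Almost surely, then, for all large $n$ there is $z_n$ with $|z_n|\le R'_n$ and $\kappa=0$ on $B(z_n,r_n)$.

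Let $t\in[n,n+1]$ with $n$ large. Since $r_n=o(t^{1/\alpha})$, we have $\Lambda_t\le t\lambda_1r_n^{-\alpha}$ on $B(z_n,1)$. Also $h_t\ge h_1/t$. Theorem 1(b) gives, for all $y$,
$$p(t,x,y)\ge c\,t^{-C}\,h_1(x)h_1(y)\,\langle x-z_n\rangle^{-\ell}\langle y-z_n\rangle^{-\ell}\,e^{-t\lambda_1r_n^{-\alpha}}.$$
For $j=2$, keep $y$ fixed. For $j=1$, integrate over $y\in B(z_n,1)$, where $h_1\ge c$. In both cases
$$\liminf_{t\to\infty}t^{-d/\ell}\log u_j(t)\ge-\Big[(1+\varepsilon)\frac{j\ell}d\,\rho\omega_db^d+\lambda_1b^{-\alpha}\Big].$$
Let $\varepsilon\downarrow0$ and optimize over $b$. ∎

## 9. Two explicit examples

Theorem 1(a) reduces explicit heat kernel estimates to the computation of $h_t$. Let $Y$ be the isotropic $\alpha$-stable process, $\delta_D(x)=\operatorname{dist}(x,D^c)$, and $t\le1$. The strong Markov property, Lemma 3.1 at scale $r$ and the Lévy system give

$$h_1(x)\le C\,\mathbb E_x[\zeta_{B(x,r)}]\Big(1+r^{-\alpha}\sup_{B(x,2r)}h_1+\int_{|z-x|\ge2r}\frac{h_1(z)\,dz}{|z-x|^{d+\alpha}}\Big).\tag{9.1}$$

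This has the following consequence. Let $g$ be 1-Lipschitz and positive on $D$, and let $b>\alpha$. Then

$$\mathbb E_x[\zeta_{B(x,g(x)/2)}]\le Cg(x)^b\ \text{ whenever }g(x)\le1\quad\Longrightarrow\quad h_1\le C'g^b\ \text{ on }D.\tag{9.2}$$

Indeed, suppose $h_1\le Cg^a$ with $a\ge0$ and $a\ne\alpha$. Then (9.1) with $r=g(x)/2$ improves the exponent to $b\wedge(a+b-\alpha)$. Start from $a=0$ and iterate, lowering the exponent slightly if it equals $\alpha$.

**Supercritical killing in an arbitrary open set.** Let $D\ne\mathbb R^d$ be any open set, and let $\kappa\asymp(\delta_D\wedge1)^{-b}$ with $b>\alpha$. By (9.2) with $g=\delta_D$, we have $h_t\le C(1\wedge\delta_D^b/t)$. The reverse bound follows from (2.5). So $p(t,x,y)$ is bounded above and below by constant multiples of
$$\Big(1\wedge\frac{\delta_D(x)^b}t\Big)\Big(1\wedge\frac{\delta_D(y)^b}t\Big)\int_Dq(t,x,z)\,e^{-ct/\delta_D(z)^b}\,q(t,z,y)\,dz,$$
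with different values of $c$ in the two bounds. The case $D=\mathbb R^d\setminus\{0\}$ was treated in [11].

**A cusp.** Let $d\ge2$, $\gamma>1$, $\kappa=0$ and $D=\{(x_1,x'):x_1>0,\ |x'|<x_1^\gamma\}$. For $x,y\in D$ with $|x|,|y|\le t^{1/\alpha}$,

$$p(t,x,y)\asymp\big(\delta_D(x)\delta_D(y)\big)^{\alpha/2}\big(|x||y|\big)^{\alpha\gamma/2}\int_{t^{1/(\alpha\gamma)}}^2s^{\gamma(d-1)-2d-2\alpha}\,ds.\tag{9.3}$$

To prove this, let $z\in D$ with $|z|\le1$. From each point of $D\cap B(z,|z|/2)$, the process jumps to $D^c$ at rate at least $c|z|^{-\alpha\gamma}$. So (9.2) with $g=|\cdot|$ gives $h_1(z)\le C|z|^{\alpha\gamma}$.

It follows that the bracket in (9.1) is bounded for $r=|x|^\gamma$. Near $x$, the set $D$ has interior and exterior tangent balls of radius comparable to $r$, and $r^\alpha\le t$. The estimates of [9] for balls and annuli therefore give $t\,h_t(x)\asymp(\delta_D(x)|x|^\gamma)^{\alpha/2}$.

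In Theorem 1(a), both $q(t,x,z)$ and $q(t,z,y)$ are comparable to $t(t^{1/\alpha}+|z|)^{-d-\alpha}$. For the upper bound, use $h_t(z)\le C|z|^{\alpha\gamma}/t$. For the lower bound, integrate over $\{t^{1/(\alpha\gamma)}\le z_1\le2,\ |z'|\le z_1^\gamma/2\}$, where $h_t\ge c$. This proves (9.3).

Formula (9.3) has a transition at $\gamma=(2d+2\alpha-1)/(d-1)$. Below this value, the dominant waiting places lie inside the cusp, at distance $t^{1/(\alpha\gamma)}$ from the tip. Above it, they lie in the bulk of $D$.

## References

1. D. Arnold, G. David, D. Jerison, S. Mayboroda, M. Filoche, *Effective confining potential of quantum states in disordered media*, Phys. Rev. Lett. 116 (2016).
2. K. Bogdan, T. Grzywny, M. Ryznar, *Heat kernel estimates for the fractional Laplacian with Dirichlet conditions*, Ann. Probab. 38 (2010).
3. K. Bogdan, T. Kulczycki, M. Kwaśnicki, *Estimates and structure of α-harmonic functions*, Probab. Theory Related Fields 140 (2008).
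4. L. Brandenburg, *On identifying the maximal ideals in Banach algebras*, J. Math. Anal. Appl. 50 (1975).
5. S. Cao, Z.-Q. Chen, *Uniform boundary Harnack principle for non-local operators on metric measure spaces*, arXiv:2410.20719.
6. X. Chen, K. Kaleta, J. Wang, *Heat kernels and Green functions for fractional Schrödinger operators with confining potentials*, arXiv:2502.11320.
7. X. Chen, P. Kim, J. Wang, *Intrinsic ultracontractivity of non-local Dirichlet forms on unbounded open sets*, arXiv:1706.08031.
8. X. Chen, P. Kim, J. Wang, *Two-sided Dirichlet heat estimates of symmetric stable processes on horn-shaped regions*, arXiv:2101.12513.
9. Z.-Q. Chen, P. Kim, R. Song, *Heat kernel estimates for the Dirichlet fractional Laplacian*, J. Eur. Math. Soc. 12 (2010).
10. S. Cho, P. Kim, R. Song, Z. Vondraček, *Factorization and estimates of Dirichlet heat kernels for non-local operators with critical killings*, J. Math. Pures Appl. 143 (2020).
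11. S. Cho, R. Song, *Fractional Laplacian with supercritical killings*, arXiv:2403.03298.
12. S. Cho, R. Song, *Approximate factorizations for non-symmetric jump processes*, arXiv preprint, April 2025.
13. M. Donsker, S. R. S. Varadhan, *Asymptotics for the Wiener sausage*, Comm. Pure Appl. Math. 28 (1975).
14. K. Kaleta, J. Lőrinczi, *Pointwise eigenfunction estimates and intrinsic ultracontractivity-type properties of Feynman–Kac semigroups for a class of Lévy processes*, Ann. Probab. 43 (2015).
15. K. Kaleta, K. Pietruska-Pałuba, *The quenched asymptotics for nonlocal Schrödinger operators with Poissonian potentials*, arXiv:1601.05597.
16. K. Kaleta, R. Schilling, *Progressive intrinsic ultracontractivity and heat kernel estimates for non-local Schrödinger operators*, arXiv:1903.12004.
17. M. Kwaśnicki, *Intrinsic ultracontractivity for stable semigroups on unbounded open sets*, Potential Anal. 31 (2009).
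18. M. Kwaśnicki, P. Mariano, H. Panzo, J. Wang, *Large time behavior of Lévy processes and their nonlocal Schrödinger semigroups*, arXiv:2610.05698.
19. H. Ôkura, *Some limit theorems of Donsker–Varadhan type for Markov process expectations*, Z. Wahrsch. Verw. Gebiete 57 (1981).
20. C. Pearcy, *An elementary proof of the power inequality for the numerical radius*, Michigan Math. J. 13 (1966).
21. J. Wang, *Quenched asymptotics for symmetric Lévy processes interacting with Poissonian fields*, arXiv:2008.05733.
22. J. Ying, *Bivariate Revuz measures and the Feynman–Kac formula*, Ann. Inst. H. Poincaré Probab. Statist. 32 (1996).
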